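\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\numberwithin{equation}{subsection}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cts}{Cts}
\DeclareMathOperator{\LC}{LC}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
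\newcommand{\F}{\mathbb{F}}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\G}{\mathbb{G}}
\newcommand{\oG}{\overline{\mathbb{G}}}
\renewcommand{\SS}{\mathbb{S}}
\newcommand{\SW}{\mathbb{SW}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\hB}{\widehat{\mathbb{B}}}
\newcommand{\hL}{\widehat{L}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Einf}{\mathbb{E}_\infty}

\title[The weak chromatic splitting conjecture]{On the weak chromatic splitting conjecture at all heights and primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We decide the weak form of Hopkins' chromatic splitting conjecture for the sphere at every height and every prime: the map $L_{h-1}\SS_p\to L_{h-1}\SS_{K(h)}$ admits a retraction if and only if $h\leq 2$. We also decide its coheight $1$ variant: the unit $\SS_{K(h-1)}\to L_{K(h-1)}\SS_{K(h)}$ admits a retraction if and only if $h-1$ is not divisible by the number of roots of unity in $\Q_p$.

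The proofs start from the two-tower isomorphism of Barthel, Mann, Ray, Schlank, Senger, Weinstein and Zhou. We use sphere-valued \'etale cochains to carry relations from their perfectoid field back to the localized sphere. The obstructions come from Chern classes and from finite subgroups of the Morava stabilizer group, and the new splittings come from a transfer.
\end{abstract}

\maketitle

\section{Introduction and main results}

Fix a prime $p$. The chromatic fracture square builds $L_h\SS_p$ from $L_{h-1}\SS_p$ and the $K(h)$-local sphere $\SS_{K(h)}$, glued along the map
\[
 \iota_h\colon L_{h-1}\SS_p\longrightarrow L_{h-1}\SS_{K(h)}.
\]
Hopkins' chromatic splitting conjecture \cite{Hovey} makes two predictions about this map.
\begin{itemize}
\item The \emph{weak} form states that $\iota_h$ admits a retraction.
\item The \emph{strong} form identifies the target with
\[
 L_{h-1}\SS_p\oplus\Sigma^{-1}L_{h-1}\SS_p\oplus X,
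\]
where $X$ is an explicit sum of shifts of the $L_n\SS_p$ with $n<h-1$.
\end{itemize}
The weak form holds for $h\leq 2$ at all primes \cite{Hovey,SY,GHM,BGH}. Localizing at $K(h-1)$ gives the \emph{coheight $1$} variants. Barthel, Mann, Ray, Schlank, Senger, Weinstein and Zhou \cite{BMR} recently proved the weak coheight $1$ conjecture when $p-1\nmid h-1$. This hypothesis is never met at $p=2$, and the result does not say whether $\iota_h$ itself splits. We answer both weak questions at all heights and primes.

\subsection{Main results}

Let $e$ be the number of roots of unity in $\Q_p$, so that $e=p-1$ for odd $p$ and $e=2$ for $p=2$. The unit and the Devinatz--Hopkins class $\zeta_h$ define a map
\[
 \SS_{K(h-1)}^{B\Z}\simeq\SS_{K(h-1)}\oplus\Sigma^{-1}\SS_{K(h-1)}\longrightarrow L_{K(h-1)}\SS_{K(h)}.
\]
All retractions below are maps of spectra.

\begin{thmx}\label{thmx:coheight}
For every prime $p$ and every $h\geq 2$, the following are equivalent.
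\begin{enumerate}
\item The integer $e$ does not divide $h-1$.
\item The unit $\SS_{K(h-1)}\to L_{K(h-1)}\SS_{K(h)}$ admits a retraction.
\item The map $\SS_{K(h-1)}^{B\Z}\to L_{K(h-1)}\SS_{K(h)}$ admits a retraction.
\end{enumerate}
\end{thmx}

Thus the hypothesis of \cite{BMR} is necessary at every odd prime, while at $p=2$ the splitting exists exactly at even heights. The original conjecture behaves differently.

\begin{thmx}\label{thmx:weak}
For every prime $p$, the map $\iota_h$ admits a retraction if and only if $h\leq 2$.
\end{thmx}

The obstruction is a relation in degree $-3$. By \cite{BSSW}, the group $\pi_{-3}\SS_{K(n)}[1/p]$ is one-dimensional over $\Q_p$ for $n\geq 2$. We specify a generator $x_n$ in \S\ref{ssec:homotopy}.

\begin{thmx}\label{thmx:relation}
For every prime $p$ and every $h\geq 3$, the nonzero classes $x_h$ and $x_{h-1}$ have the same image in $\pi_{-3}L_{K(h-1)}\SS_{K(h)}[1/p]$.
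\end{thmx}

\begin{corx}\label{corx:strong}
For every prime $p$ and every $h\geq 3$, there is no equivalence
\[
 L_{h-1}\SS_{K(h)}\simeq L_{h-1}\SS_p\oplus\Sigma^{-1}L_{h-1}\SS_p\oplus X
\]
in which $X$ is $K(h-1)$-acyclic. In particular, the strong form fails.
\end{corx}

\begin{rmk}
For odd $p$, the implication (1)$\Rightarrow$(3) of Theorem~\ref{thmx:coheight} is due to \cite{BMR}. At $p=2$ it was known for $h=2$ \cite{BGH}. The failure of (2) for $h=p$ odd is reported in \cite{BS}. The preprint \cite{OAIweak} shows that $\iota_h$ has no retraction for $h=p\geq 5$ and for $h=p+1\geq 8$, by finding a power of $\beta_1$ in its kernel. Our proof of (2)$\Rightarrow$(1) likewise looks for classes of high cohomological degree that must die.

The closest precursor of Theorem~\ref{thmx:relation} is \cite{OAIrational}. For $h=3$ and $p\geq 5$, it compares the two degree-three classes in the completed spectrum $\hB$ by means of Drinfeld space, and it deduces that the strong form fails. It leaves the weak form open. For these $h$ and $p$, Theorem~\ref{thmx:weak} could also be obtained by combining that result with the strong coheight $1$ splitting for $p>h+1$ in \cite{OAIfiltered}. We use none of these four preprints.
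\end{rmk}

\begin{rmk}
We do not determine the homotopy type of $L_{K(h-1)}\SS_{K(h)}$. In particular, we do not address the half sphere conjecture of \cite{BMR}, whose case $p=h+1$ is not covered by \cite{OAIfiltered}.
\end{rmk}

\subsection{Overview of the proofs}

Put $t=h-1$ and $Y=L_{K(t)}\SS_{K(h)}$. The spectrum $Y$ is the fixed points of a Lubin--Tate theory $\B$ over a valued field $L$. The geometry of \cite{BMR} describes the completion $\hL$, and so it produces maps \emph{out of} $Y$. To obstruct a retraction we need relations \emph{in} $Y$. Our starting point is that $L$ and $\hL$ have the same \'etale cohomology, and that \'etale cochains with values in the sphere map to $\B$. Any relation among \'etale classes over $\hL$ therefore holds over $L$.

Over $\hL$ there is a universal surjection $\OO(1/h)\to\OO(1/t)$ of vector bundles on the Fargues--Fontaine curve, whose kernel has rank one. The Whitney formula for its second Chern class gives Theorem~\ref{thmx:relation}. The link between \'etale Chern classes and continuous group cohomology goes back to Huber--Kings \cite{HK}, and Chern classes of pro-\'etale vector bundles are used for this purpose by Pan--Petrov \cite{PP}. Sphere-valued cochains of the stabilizer group also appear in \cite{OAIfiltered}.

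For Theorem~\ref{thmx:coheight}, the quotient of $\Spd\hL$ by the determinant one subgroup at height $h$ has the cohomology of a sphere $S^h$. When $p=2$ and $h$ is even, its quotient by $\pm1$ has the cohomology of $\mathbb{RP}^h$. The Euler characteristic is $1$, so a transfer in the manner of Becker--Gottlieb \cite{BeckerGottlieb} provides the retraction. When $e\mid t$, the height $t$ stabilizer group contains noncentral $p$-torsion. A retraction would then give an equivariant map to $E_t$ from a cochain spectrum of dimension $h+1$. We rule this out using a quotient of $E_t$ whose homotopy has a long gap below degree zero. The quotient is built from norms, following Hill--Hopkins--Ravenel \cite{HHR}.

\subsection{Outline of the paper}

Section~\ref{sec:cochains} states the results of \cite{BMR} that we use and constructs the \'etale cochains. Section~\ref{sec:chern} proves Theorems~\ref{thmx:weak} and~\ref{thmx:relation} and Corollary~\ref{corx:strong}. Sections~\ref{sec:transfer} and~\ref{sec:obstruction} prove the two directions of Theorem~\ref{thmx:coheight}.

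\subsection*{Notation}
\begin{itemize}
\item $h\geq 2$, $t=h-1$, $Y=L_{K(t)}\SS_{K(h)}$, and $k=\F_{p^{ht}}$.
\item For $n=h,t$, we write $\Gamma_n$ for the Honda formal group over $k$, $E_n$ for its Lubin--Tate theory, and $D_n$ for the division algebra of its quasi-endomorphisms.
\item $\oG_n=\OO_{D_n}^\times$, $\G_n=\oG_n\rtimes\Gal(k/\F_p)$, and $\G_{h,t}=\G_h\times_{\Gal(k/\F_p)}\G_t$.
\item $S\oG_h$ is the kernel of $\det\colon\oG_h\to\Z_p^\times$, and $\oG_h^1$ is the preimage of the torsion subgroup.
\item $\Cts$ and $\LC$ denote continuous and locally constant functions, and $\SW$ denotes spherical Witt vectors.
\item Cohomology and homotopy fixed points of profinite groups are continuous. We use the same symbol for a solid spectrum and its value on a point.
\end{itemize}

\section{Torii's spectrum and its \'etale cochains}\label{sec:cochains}

In this section we recall what is known about $\hL$ and set up the passage from $\hL$ back to $L$.

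\subsection{Recollections}

Let $K=k(\!(u_t)\!)$ be the residue field of $\pi_0L_{K(t)}E_h$, and let $\Gamma^{\mathrm{un}}$ be the base change to $K$ of the universal deformation of $\Gamma_h$, viewed as a $p$-divisible group. The Gross--Torii extension $L/K$ classifies isomorphisms between $\Gamma_t$ and the identity component of $\Gamma^{\mathrm{un}}$. It is Galois with group $\oG_t$, and $\G_{h,t}$ acts on it. Scalars commute with isomorphisms of formal groups, so
\begin{equation}\label{eq:diagonal}
 \text{the diagonal subgroup $\Z_p^\times\subset\oG_h\times\oG_t$ acts trivially on $L$.}
\end{equation}
For a profinite set $S$, put $L(S)=\colim_{K'}\Cts(S,K')$, where $K'$ runs over the finite subextensions of $L/K$. Put $\hL(S)=\Cts(S,\hL)$, where $\hL$ is the completion of $L$.

\begin{thm}[\cite{BMR}]\label{thm:input}
The following hold at every prime.
\begin{enumerate}
\item \textup{(\S\S4.3--4.6)} Lubin--Tate theory is a functor $E(-)$ from a category of pairs $(R,\Gamma)$, closed under \'etale base change, to even $\Einf$-rings. Each $\pi_nE(-)$ satisfies \'etale descent in $D(\Z)$. The formulas $\B(S)=E(L(S),\Gamma^{\mathrm{un}})$ and $\hB(S)=E(\hL(S),\Gamma_t)$ define $K(t)$-local solid $\Einf$-rings with $\G_{h,t}$-action. There are equivariant ring maps $E_h\to\B\leftarrow E_t$ and $\B\to\hB$, and $\B\simeq L_{K(t)}(E_t\otimes_{\SW(k)}E_h)$.
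\item \textup{(\S4.6, \S5.3)} We have $Y\simeq\B^{h\G_{h,t}}$, and $\B^{h\oG_h}\simeq L_{K(t)}(E_t\otimes Y)$ equivariantly for $\oG_t$.
\item \textup{(\S2.7)} The field $\hL$ is perfectoid. Equivariantly for $\oG_h\times\oG_t$, the diamond $\Spd\hL$ classifies surjections $\OO(1/h)\to\OO(1/t)$ on the Fargues--Fontaine curve.
\item \textup{(\S\S3.5--3.6)} Let $\Omega=\Spd\hL/S\oG_h$. The solid module $H^i(S\oG_h,\hL)=H^i(\Omega,\OO)$ is the discrete module $k$ for $i=0,h$ and vanishes otherwise. The map
\[
 H^i(\Omega,\OO)\otimes_k\Cp^\flat\to H^i(\Omega\times_k\Spd\Cp,\OO)
\]
is an isomorphism of solid modules.
\end{enumerate}
\end{thm}

The second equivalence in (2) is proved in \cite[\S5.3]{BMR} for $\oG_h^1$, by a descendability argument that does not involve $p$; one then takes fixed points for $\oG_h/\oG_h^1\cong\Z_p$. For the last assertion of (4), it is shown there that the target is one-dimensional or zero, and that $H^i(\Omega,\OO)$ is its subspace of Frobenius invariants.

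We also use two classical facts. First, $\SS_{K(n)}\to E_n$ is descendable in $K(n)$-local spectra, by the Hopkins--Ravenel theorem; see \cite{Mathew}. Second, a compact $p$-adic Lie group $G$ without $p$-torsion has finite $p$-cohomological dimension \cite{Lazard,Serre}. A complete valued field of characteristic $p$ with a continuous isometric $G$-action is a countable surjective limit of discrete modules, so its $G$-cohomology is then bounded.

\subsection{\'Etale cochains}

Let $T$ be a bounded below spectrum with finitely generated homotopy groups. For an $\F_p$-algebra $R$, set
\[
 R\Gamma(R;T)=\lim_{m,n}R\Gamma_{\text{\'et}}\bigl(\Spec R,(\tau_{\leq n}T)/p^m\bigr),
\]
with constant coefficients. This is an exact functor of $T$.

\begin{defn}
For a closed subgroup $G\subset\oG_h\times\oG_t$, define
\begin{align*}
 \CC_G(T)&=\Bigl(\colim_{k'}\Tot R\Gamma\bigl(L(G^\bullet)\otimes_kk';T\bigr)\Bigr)^\wedge_p,\\
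 \B_G&=L_{K(t)}\colim_{k'}\bigl(\B^{hG}\otimes_{\SW(k)}\SW(k')\bigr),\\
 \MM_G&=[\Spd\hL/G]\times_k\Spd\bar k,
\end{align*}
where $k'$ runs over the finite extensions of $k$ in $\bar k$. Also put $\SS_p^{hG}=\Tot\LC(G^\bullet,\SS)^\wedge_p$.
\end{defn}

Note that $\CC_G(T)$ depends only on the solid ring $L$ with its $G$-action. We write $\varphi$ for the $p$th power map.

\begin{proposition}\label{prop:cochains}
\leavevmode
\begin{enumerate}
\item There is a natural map $\CC_G(\SS)\to\B_G$. Its composite with $\SS_p^{hG}\to\CC_G(\SS)$ is the map induced by the unit of $\B$.
\item The complex $\CC_G(\F_p)$ is the fiber of $\varphi-1$ on $R\Gamma(G,\hL)\otimes_k\bar k$, and $\CC_G(\Z)\simeq R\Gamma(\MM_G,\Z_p)$. If all $H^i(G,\hL)$ are finite-dimensional, then $H^i(\CC_G(\F_p))$ has the same dimension as $H^i(G,\hL)$.
\item Suppose that $R\Gamma(G,\hL)$ is bounded and that $H^i(\CC_G(\F_p))=0$ for $i>d$. Then $\CC_G(T)$ is $(-d)$-connective for connective $T$. Moreover $\CC_G(\Z)\simeq(\CC_G(\SS)\otimes\Z)^\wedge_p$, and $\CC_G(\SS)\to\CC_G(\Z)$ is an isomorphism on homotopy groups after inverting $p$.
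\end{enumerate}
\end{proposition}

\begin{proof}
(1) The presheaf $(\tau_{\leq n}E(-))/p^m$ is bounded above, so it is an \'etale sheaf by Theorem~\ref{thm:input}(1). The unit map to it from the constant presheaf $(\tau_{\leq n}\SS)/p^m$ therefore factors uniquely through the sheafification. In the limit we get a map $R\Gamma(R;\SS)\to E(R,\Gamma)$, natural in the pair. Apply it to $L(G^\bullet)\otimes_kk'$, using $E(L(S)\otimes_kk',\Gamma^{\mathrm{un}})\simeq\B(S)\otimes_{\SW(k)}\SW(k')$. As functors of $S$, both sides are $p$-complete and turn finite disjoint unions into products. A map between them under the constant presheaf $\SS$ is thus a map under $\LC(S,\SS)^\wedge_p$.

(2) By Artin--Schreier theory, $R\Gamma(R;\F_p)$ is the fiber of $\varphi-1$ on $R$. Let $\mm_L$ and $\mm_{\hL}$ be the valuation ideals. The operator $\varphi-1$ is bijective on $\mm_L(S)=\colim\Cts(S,\mm_{K'})$ and on $\mm_{\hL}(S)$, with inverse $-\sum_n\varphi^n$. The quotients agree:
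\[
 L(S)/\mm_L(S)=\LC(S,L/\mm_L)=\hL(S)/\mm_{\hL}(S).
\]
Hence $L(S)\to\hL(S)$ induces an equivalence on the fibers of $\varphi-1$, and the same holds over each $k'$. This gives the first assertion.

The structure sheaf is acyclic on the affinoid perfectoid space $\Spd\hL\times S$, so the same fiber computes its cohomology with $\F_p$-coefficients. By descent along $G$ and continuity in $k'$ \cite[\S14]{Scholze}, the comparison map $\CC_G(\Z)\to R\Gamma(\MM_G,\Z_p)$ is an equivalence modulo $p$, and so is an equivalence. Finally, $\varphi$ is bijective on $\hL$. On a finite-dimensional $\bar k$-vector space with bijective $\varphi$, the map $\varphi-1$ is onto and its kernel is an $\F_p$-form. This gives the last assertion.

(3) For connective $T$, the terms of the colimit defining $\CC_G(T)$ are bounded below uniformly in $T$ and $k'$, as one sees from the Postnikov tower of $T$. Hence $\CC_G(T)\to\CC_G(\tau_{\leq n}T)$ is arbitrarily highly connected for large $n$. The target is a finite extension of nonnegative suspensions of $\CC_G(\F_p)$ and $\CC_G(\Z)$. Both are $(-d)$-connective, which proves the first claim. The assembly map $\CC_G(\SS)\otimes T\to\CC_G(T)$ is an equivalence for finite $T$, and approximating $\Z$ by its skeleta gives the second claim. For the third, each homotopy group of $\CC_G(\tau_{\geq1}\SS)$ depends on only finitely many positive stems, so it is killed by a power of $p$.
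\end{proof}

\section{Chern classes and the weak splitting conjecture}\label{sec:chern}

We define the degree-three classes as second Chern classes, compare them on the tower, and then lift the comparison to homotopy groups.

\subsection{Classes of degree three}

A vector bundle $\mathcal V$ of rank $n$ on a v-stack $\mathcal X$ over $\Spd\Q_p$ defines a map to the classifying stack of $\GL_n^\diamondsuit$. Pulling back the algebraic \'etale Chern classes of $B\GL_{n,\Q_p}$ gives classes $c_i(\mathcal V)\in H^{2i}(\mathcal X,\Z_p(i))$. Put $s=c_1^2-2c_2$. By the universal cases, $s$ is additive in short exact sequences and
\begin{equation}\label{eq:end}
 s(\End\mathcal V)=2n\,s(\mathcal V)-2c_1(\mathcal V)^2.
\end{equation}

Let $F/\Q_p$ be finite and let $G$ be a compact $p$-adic Lie group. A continuous $F$-linear representation $V$ of $G$ gives a vector bundle on $[\Spd F/G]$, whose cohomology is that of $G\times\Gal_F$. By local duality, $H^i(F,\Q_p(2))$ vanishes for $i\neq1$, and $H^1(\Q_p,\Q_p(2))$ is one-dimensional. Fix a generator $\kappa$ of the latter. The K\"unneth formula gives
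\[
 H^4([\Spd F/G],\Z_p(2))[1/p]=H^3(G,\Q_p)\otimes H^1(F,\Q_p(2)).
\]
Since $H^0(F,\Q_p(1))=0$, every K\"unneth component of $c_1(V)^2$ has Galois degree at least two. Thus
\begin{equation}\label{eq:c1}
 c_1(V)^2=0\quad\text{after inverting $p$.}
\end{equation}
For a representation $W$ over $\Q_p$, define $\xi(W)\in H^3(G,\Q_p)$ by $s(W)=\xi(W)\otimes\kappa$. Using the adjoint action of $\G_n$ on $D_n$, put
\[
 \xi_n=\tfrac1{2n}\,\xi(D_n)\in H^3(\G_n,\Q_p).
\]

\begin{lemma}\label{lem:nonzero}
For $n\geq2$, the restriction of $\xi_n$ to $\oG_n$ is nonzero.
\end{lemma}

\begin{proof}
We use Lazard's comparison with Lie algebra cohomology \cite{Lazard}. For $N\geq2$, the group $H^3(\GL_N(\Z_p),\Q_p)$ is spanned by the cocycle $\tr(a[b,c])$, compatibly with stabilization. Since $\xi(W\oplus\Q_p)=\xi(W)$, there is one constant $\lambda$ such that $\xi(W)$ is $\lambda$ times the class of $\tr_W(a[b,c])$ for all $W$. For $W=D_n$ this cocycle is the Cartan cocycle of the Killing form, whose class is nonzero when $n\geq2$. It remains to see that $\lambda\neq0$.

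Suppose $\lambda=0$. Then $c_2$ of the standard representation of $\GL_N(\Z_p)$ is torsion for every $N$. Restrict it to the underlying discrete group and pair it with classes in $H_3$. This pairing defines Soul\'e's Chern class
\[
 c_{2,1}\colon K_3(\Z_p)\to H^1(\Q_p,\Z_p(2)),
\]
whose image therefore lies in the finite torsion subgroup.

On the other hand, $c_{2,1}\colon K_3(\Q_p;\Z/p^m)\to H^1(\Q_p,\Z/p^m(2))$ is onto \cite{Levine,MS}. The torsion subgroup of $K_2(\Q_p)$ is finite \cite{Merkurjev}, and $K_3(\Z_p)\to K_3(\Q_p)$ is onto because $K_2(\F_p)=0$. So the image of $K_3(\Z_p)$ in $H^1(\Q_p,\Z/p^m(2))$ has index bounded independently of $m$. The latter group has order at least $p^m$, a contradiction.
\end{proof}

\subsection{The Whitney formula on the tower}

Let $G=\oG_h\times\oG_t$ and $\MM=\MM_G$.

\begin{proposition}\label{prop:whitney}
The classes $\xi_h$ and $\xi_t$ have the same image in $H^3(\MM,\Z_p)[1/p]$.
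\end{proposition}

\begin{proof}
Let $F=W(k)[1/p]$ and $\breve\Q_p=W(\bar k)[1/p]$, and put $\breve\MM=\MM\times_{\bar k}\Spd\breve\Q_p$. Let $V_n$ be the isocrystal over $k$ that defines $\OO(1/n)$. It is an $n$-dimensional $F$-linear representation of $\oG_n$ with $\End V_n\cong D_n\otimes F$. By \eqref{eq:end} and \eqref{eq:c1}, we have $s(V_n)=\xi_n\otimes\kappa$ after inverting $p$.

A point of $\Spd\breve\Q_p$ with values in a perfectoid space $S$ is an untilt $S^\sharp$. It maps to the Fargues--Fontaine curve of $S$, and $\OO(1/n)$ pulls back to $V_n\otimes_F\OO_{S^\sharp}$. Theorem~\ref{thm:input}(3) therefore gives an exact sequence of vector bundles on $\breve\MM$:
\[
 0\to\mathcal L\to V_h\otimes\OO\to V_t\otimes\OO\to0.
\]
Taking determinants shows that $\mathcal L$ comes from a character of $G$. Hence $s(\mathcal L)=c_1(\mathcal L)^2$ is torsion by \eqref{eq:c1}, and additivity gives
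\begin{equation}\label{eq:relation}
 (\xi_h-\xi_t)\cup\kappa=0\quad\text{in }H^4(\breve\MM,\Z_p(2))[1/p].
\end{equation}

It remains to cancel $\kappa$. For a profinite set $S$, the map $\varphi-1$ is onto on $\Cts(S,\Cp^\flat)$ with kernel $\LC(S,\F_p)$. By Theorem~\ref{thm:input}(4) and Artin--Schreier theory, the projection
\[
 \Omega_{\Cp}\times S\to\Omega_{\bar k}\times S
\]
induces an isomorphism on cohomology with $\F_p$-coefficients. Let $I=\Gal_{\breve\Q_p}$, acting trivially on $\Omega_{\bar k}$. Descent along $\Z_p^\times\times\oG_t\times I$ shows that $\breve\MM\to\MM\times BI$ induces an isomorphism on cohomology with coefficients in $\Z/p^m(2)$ for all $m$, and hence in $\Z_p(2)$.

The groups $H^i(\MM,\Z_p)$ are finitely generated, since $H^*(\Omega_{\bar k},\F_p)$ is finite and $\Z_p^\times\times\oG_t$ is a compact $p$-adic Lie group. The K\"unneth formula therefore applies, and
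\[
 H^3(\MM,\Z_p)\otimes_{\Z_p}H^1(I,\Z_p(2))\to H^4(\breve\MM,\Z_p(2))
\]
is injective. Finally, $\kappa$ has nonzero restriction to $I$ because $H^0(I,\Q_p(2))=0$. So \eqref{eq:relation} gives the claim.
\end{proof}

\subsection{Passage to homotopy groups}\label{ssec:homotopy}

For an open subgroup $U\subset\G_n$, the descent spectral sequence for $E_n^{hU}$ has a horizontal vanishing line on a finite page. Each row $H^*(U,\pi_jE_n)$ with $j\neq0$ is killed by a power of $p$, because $U$ contains an open subgroup of the center. As in \cite{BSSW}, this gives isomorphisms, compatible with restriction,
\begin{equation}\label{eq:rational}
 \pi_{-3}E_n^{hU}[1/p]\cong H^3(U,\pi_0E_n)[1/p].
\end{equation}
Define $x_n\in\pi_{-3}\SS_{K(n)}[1/p]$ to be the image of $\xi_n$ for $U=\G_n$. The inclusion of the Witt vectors into the Lubin--Tate ring has a continuous equivariant additive retraction \cite[Proposition 2.5.1]{BSSW}. So $x_n\neq0$ for $n\geq2$ by Lemma~\ref{lem:nonzero}.

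\begin{proof}[Proof of Theorem~\ref{thmx:relation}]
Let $U_n=1+p^2\OO_{D_n}$ and $U=U_h\times U_t$. These groups are torsion-free, so they have finite cohomological dimension. Hence $\pi_{-3}\SS_p^{hU_n}[1/p]\cong H^3(U_n,\Q_p)$. Let $\tilde x_n$ correspond to $\xi_n$. By \eqref{eq:rational}, the classes $\tilde x_n$ and $x_n$ have the same image in $\pi_{-3}E_n^{hU_n}[1/p]$.

By Proposition~\ref{prop:cochains}(2) and (3), we have $\pi_{-3}\CC_U(\SS)[1/p]\cong H^3(\MM_U,\Z_p)[1/p]$. Pulling Proposition~\ref{prop:whitney} back to $\MM_U$ shows that $\tilde x_h$ and $\tilde x_t$ agree in this group. By Proposition~\ref{prop:cochains}(1), the classes $x_h$ and $x_t$ then agree in $\pi_{-3}\B_U[1/p]$.

It now suffices to show that $Y\to\B^{hU}\to\B_U$ is injective on homotopy groups after inverting $p$. The second map is split, because $\SW(k)\to\SW(\bar k)$ splits as a map of $p$-complete $\SW(k)$-modules. For the first, write $Y=(\B^{hU})^{hQ}$ with $Q=\G_{h,t}/U$ finite. Restriction followed by transfer is multiplication by an element $q\in\pi_0Y$ whose image in $\pi_0\B$ is $|Q|$. The map $Y\to\B$ is $K(t)$-locally descendable, being the composite of a localization of $\SS_{K(h)}\to E_h$ and a base change of $\SS_{K(t)}\otimes\SW(k)\to E_t$. So the kernel of $\pi_0Y\to\pi_0\B$ consists of nilpotent elements. Thus $q-|Q|$ is nilpotent, and $q$ is a unit in $\pi_0Y[1/p]$.
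\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmx:weak}]
The cases $h\leq2$ were recalled in the introduction. Let $h\geq3$, and suppose that $\rho$ is a retraction of $\iota_h$. We obtain a commutative square
\[
\begin{array}{ccc}
 L_t\SS_{K(h)}&\xrightarrow{\ \ \rho\ \ }&L_t\SS_p\\
 \downarrow&&\downarrow\\
 Y&\xrightarrow{L_{K(t)}\rho}&\SS_{K(t)}
\end{array}
\]
whose lower map is a retraction of the unit. Since $\pi_{-3}L_t\SS_p[1/p]=0$, the upper route sends $x_h$ to zero. By Theorem~\ref{thmx:relation}, the lower route sends it to $x_t\neq0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corx:strong}]
Such an equivalence would give $Y\simeq\SS_{K(t)}\oplus\Sigma^{-1}\SS_{K(t)}$. The ring $\pi_0L_{K(t)}(E_t\otimes Y)$ would then be free of rank one over $\pi_0E_t$, and so generated by $1$. Hence the unit of $Y$ followed by the first projection is an equivalence. In particular $x_t$ has nonzero image in $\pi_{-3}Y[1/p]$, and so does $x_h$ by Theorem~\ref{thmx:relation}. But $\pi_{-3}L_t\SS_{K(h)}[1/p]$ comes entirely from the summand $X$, which the localization map to $Y$ kills.
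\end{proof}

\section{A transfer at the prime 2}\label{sec:transfer}

In Theorem~\ref{thmx:coheight}, the implication (3)$\Rightarrow$(2) is immediate, and (1)$\Rightarrow$(3) for odd $p$ is proved in \cite{BMR}. Here we prove (1)$\Rightarrow$(3) in the remaining case. Throughout this section, $p=2$ and $h$ is even.

\subsection{The cohomology of a real projective space}

Let $w\in H^1(\oG_h^1,\F_2)$ be the class of $\det\colon\oG_h^1\to\{\pm1\}$.

\begin{proposition}\label{prop:RP}
We have $H^*(\oG_h^1,\hL)\cong k[w]/(w^{h+1})$, and these solid modules are discrete.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:input}(4), the Hochschild--Serre spectral sequence for $S\oG_h\subset\oG_h^1$ has two rows, in degrees $0$ and $h$. Each is free of rank one over $H^*(\{\pm1\},k)=k[w]$. The differential $d_{h+1}$ either vanishes or takes the generator of the upper row to a unit multiple of $w^{h+1}$.

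The only element of order two in $D_h^\times$ is $-1$, and $\det(-1)=1$ because $h$ is even. So $w$ vanishes on every elementary abelian subgroup of $\oG_h^1$. By Quillen's theorem for compact $p$-adic Lie groups \cite[\S13]{Quillen}, the class $w$ is nilpotent in $H^*(\oG_h^1,\F_2)$, and hence in $H^*(\oG_h^1,\hL)$. Therefore $d_{h+1}\neq0$.
\end{proof}

\subsection{The retraction}

Let $P=\hB^{h\oG_h^1}$ and $\bA_h=P^{h\G_t}$, and let $\SS_{K(h),\infty}$ be the half sphere, that is, the fixed points of $E_h$ under $\oG_h^1\rtimes\Gal(k/\F_p)$. As in \cite{BMR}, the map $\B\to\hB$ induces a map of $\Einf$-rings
\begin{equation}\label{eq:toA}
 L_{K(t)}\SS_{K(h),\infty}\to\bA_h.
\end{equation}
It is equivariant for a copy of $\Z$ that is dense in $\oG_h/\oG_h^1\cong\Z_2$. The homotopy fixed points of $\Z$ on the source are $Y$.

\begin{proposition}\label{prop:dimension}
The spectrum $\bA_h$ is dualizable in the $K(t)$-local category, and the trace of its identity is a unit in $\pi_0\SS_{K(t)}$.
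\end{proposition}

\begin{proof}
Let $\mathbb K=E_t/(2,u_1,\dots,u_{t-1})$, a perfect $E_t$-module with $\pi_*\mathbb K=k[u^{\pm1}]$. The group $\oG_h^1$ acts $E_t$-linearly on $\hB$, so there is a spectral sequence
\[
 H^*(\oG_h^1,\hL)[u^{\pm1}]\Longrightarrow\pi_*(P\otimes_{E_t}\mathbb K).
\]
By Proposition~\ref{prop:RP}, its $E_2$-page is discrete, of dimension $h+1$ over $k[u^{\pm1}]$. Differentials preserve the parity of the dimension, so the abutment is discrete of finite odd dimension. It follows that $P$ is discrete as a $K(t)$-local solid spectrum and that $\pi_*P$ is finitely generated over $\pi_*E_t$. As the latter ring is regular and graded local, $P$ is built from finitely many suspensions of $E_t$. The number of these cells is odd.

A continuous action on a discrete object is smooth \cite[Appendix A]{BMR}. As at the end of \cite[\S5.2]{BMR}, the semilinear $\G_t$-action on $P$ is therefore a descent datum along the descendable map $\SS_{K(t)}\to E_t$. Hence $L_{K(t)}(E_t\otimes\bA_h)\simeq P$, and $\bA_h$ is dualizable by \cite[Theorem 8.6]{HoveyStrickland}. The trace of its identity maps to the Euler characteristic of $P$ in $\pi_0E_t$, which is an odd integer. A self-map of $\SS_{K(t)}$ that becomes invertible over $E_t$ is an equivalence.
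\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmx:coheight}, \textup{(1)}$\Rightarrow$\textup{(3)} for $p=2$]
Multiplication followed by the trace defines a map
\[
 \tau\colon\bA_h\to\End(\bA_h)\to\SS_{K(t)}.
\]
This construction is natural for automorphisms of the algebra $\bA_h$, so $\tau$ is $\Z$-equivariant. By Proposition~\ref{prop:dimension}, the equivariant composite
\[
 \SS_{K(t)}\to L_{K(t)}\SS_{K(h),\infty}\xrightarrow{\eqref{eq:toA}}\bA_h\xrightarrow{\ \tau\ }\SS_{K(t)}
\]
is an equivalence. Taking homotopy fixed points for $\Z$ gives the retraction of $\SS_{K(t)}^{B\Z}\to Y$.
\end{proof}

\section{The obstruction in coheight 1}\label{sec:obstruction}

We now prove the implication (2)$\Rightarrow$(1) of Theorem~\ref{thmx:coheight}. Assume throughout that $t=ef$ for an integer $f$, and put $d=t+2=h+1$. Let $E=E(\bar k,\Gamma_t)$ and $A=\CC_{\oG_h}(\SS)$, with their actions of the discrete group underlying $\oG_t$.

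By Theorem~\ref{thm:input}(2), we have $\B_{\oG_h}\simeq L_{K(t)}(E\otimes Y)$. By Proposition~\ref{prop:cochains}(1), a retraction $Y\to\SS_{K(t)}$ would therefore induce a $\oG_t$-equivariant map
\begin{equation}\label{eq:r}
 r\colon A\to L_{K(t)}(E\otimes Y)\to E
\end{equation}
compatible with the maps from $\SS$. We show that no such map exists. The case $p=t=2$ needs a separate argument, given in \S\ref{ssec:tmf}.

\subsection{A dimension bound}

Let $Z$ be the $p$-primary torsion subgroup of $\Z_p^\times$, which is trivial for odd $p$ and is $\{\pm1\}$ for $p=2$. Put $G'=\oG_h$ for odd $p$, and $G'=\det^{-1}(1+4\Z_2)$ for $p=2$. Then $\oG_h=Z\times G'$ and $G'$ has no $p$-torsion. Indeed, for odd $p$ we have $p-1\nmid h$, while for $p=2$ the height $h$ is odd and $\det(-1)=-1$.

\begin{lemma}\label{lem:bound}
For every finite $p$-subgroup $Q\subset\oG_t$, the cohomology $H^*(G'\times Q,\hL)$ is finite-dimensional and vanishes above degree $d$.
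\end{lemma}

\begin{proof}
For $Q=1$ this follows from Theorem~\ref{thm:input}(4), since $G'/S\oG_h$ has $p$-cohomological dimension one. In general, represent $R\Gamma(G',\hL)$ by a minimal complex $J^\bullet$ of injective $k[Q]$-modules. Its differentials vanish on socles, so $H^i(G'\times Q,\hL)=(J^i)^Q$. Each $J^i$ is free of finite rank.

The group $Q$ acts faithfully on $\hL$. By the normal basis theorem, $R\Gamma(G'\times Q,\hL)\simeq R\Gamma(G',\hL^Q)$, which is bounded because $G'$ has no $p$-torsion. So $J^\bullet$ has a last nonzero term $J^n$. A surjection $J^{n-1}\to J^n$ would split, contradicting minimality. Hence $H^n(G',\hL)\neq0$, and so $n\leq d$.
\end{proof}

\begin{proposition}\label{prop:A}
\leavevmode
\begin{enumerate}
\item The spectrum $A$ is $(-d)$-connective, and $(A\otimes\Z)^\wedge_p\simeq\CC_{\oG_h}(\Z)$.
\item The action of $\oG_t$ on $A$ factors through $\oG_t/\Z_p^\times$.
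\item For every finite $p$-subgroup $Q\subset\oG_t$ and every $i>d$, the group $H^i(Q,\CC_{\oG_h}(\Z))$ is killed by $|Z|$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eq:diagonal}, the two copies of $Z$, in $\oG_h$ and in $\oG_t$, act on $\hL$ in the same way. So Lemma~\ref{lem:bound} with $Q=Z$ bounds $H^*(\oG_h,\hL)$, and (1) follows from Proposition~\ref{prop:cochains}.

Again by \eqref{eq:diagonal}, the group $(\oG_h\times\oG_t)/\Z_p^\times$ acts on $L$. It contains $\oG_h$ as a normal subgroup with quotient $\oG_t/\Z_p^\times$, which gives (2).

For (3), homotopy fixed points commute with filtered colimits of coconnective complexes, so
\[
 \CC_{\oG_h}(\Z)^{hQ}\simeq\CC_{G'\times Q}(\Z)^{hZ}.
\]
The complex $\CC_{G'\times Q}(\Z)$ has no cohomology above degree $d$, by Lemma~\ref{lem:bound} and Proposition~\ref{prop:cochains}. Now use restriction and transfer for $Z$.
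\end{proof}

\subsection{A quotient of Lubin--Tate theory with a gap}

Let $\zeta$ be a root of unity of order $p$ if $p$ is odd, and of order $4$ if $p=2$. The field $\Q_p(\zeta)$ is totally ramified of degree $e$. Its unramified extension $F$ of degree $f$ has degree $t$ over $\Q_p$, so it embeds in $D_t$. This gives commuting subgroups $C=\langle\zeta\rangle$ and $\Theta=\mu_{p^f-1}(F)$ of $\oG_t$. We have $Z\subset C$ and $[C:Z]=p$.

\begin{proposition}\label{prop:gap}
Assume $(p,t)\neq(2,2)$. There is a $C$-equivariant map of spectra $E\to M$ such that:
\begin{enumerate}
\item $\pi_jM=0$ for $-d<j<0$;
\item $\pi_0M$ is $p$-complete, and the image in it of $|Z|\in\pi_0E$ is not of the form $\sum_{g\in C}gm$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the cotangent space.} Let $\mm\subset\pi_0E$ be the maximal ideal and $N=\mm/(p,\mm^2)$. The group $\Theta$ acts on $\pi_2E/\mm$ by a faithful character $\chi$, and $C$ acts trivially there. Choose the usual parameters $u_1,\dots,u_{t-1}$ and a unit $u\in\pi_2E$. The element $u_iu^{p^i-1}$ is invariant modulo $(p,u_1,\dots,u_{i-1})$. So the eigencharacters of $\Theta$ on $N$ are the $\chi^{1-p^i}$ for $1\leq i<t$, and these depend exactly on $i$ modulo $f$. Write $N=\bigoplus_{i=0}^{f-1}N_i$ accordingly. Then $\Theta$ acts trivially on $N_0$, and $\dim N_i=e$ for $i\neq0$.

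We claim that each $N_i$ is a cyclic $\bar k[C]$-module. The Dieudonn\'e module $\mathbb D$ of $\Gamma_t$ over $\bar k$ is free of rank one over $\OO_F\otimes_{\Z_p}W(\bar k)$: it is torsion-free over this product of discrete valuation rings, and Frobenius permutes the factors transitively. Hence every $\Theta$-eigenspace of $\mathbb D/p$ is isomorphic to $\bar k[\zeta]/(\zeta-1)^e$, which is uniserial. By Grothendieck--Messing theory, $N$ is a twist by a character of the Hodge submodule of $\mathbb D/p$. This proves the claim.

For $1\leq i<f$, choose $y_i\in\mm\cdot\pi_{2(p^i-1)}E$ whose image generates $N_i\,u^{p^i-1}$ over $\bar k[C]$. By averaging, we may take $y_i$ to be $\Theta$-invariant. Up to units, the elements $\zeta^jy_i$ with $0\leq j<e$, together with $p$, are part of a regular system of parameters. Let
\[
 \overline E=\bigotimes_{1\leq i<f,\ 0\leq j<e}E/\zeta^jy_i,
\]
a $\Theta$-equivariant $E$-module; all tensor products here are over $E$. The ring $R=\pi_0\overline E$ is complete, local and $p$-torsion-free, and its cotangent space is spanned by $p$ and $N_0$. As $|\Theta|$ is prime to $p$, the group $\Theta$ acts trivially on $R$, and it acts on $\pi_{2n}\overline E$ through the Teichm\"uller lift of $\chi^n$. Hence $\pi_0\overline E^{h\Theta}=R$, and the homotopy of $\overline E^{h\Theta}$ lies in degrees divisible by $2(p^f-1)$.

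\emph{Step 2: an equivariant model.} We first make $E/y_i$ equivariant for $Z\times\Theta$. For odd $p$ there is nothing to do. For $p=2$, Hahn and Shi \cite{HahnShi} show that the restriction map $\pi^{Z}_{n(1+\sigma)}E\to\pi_{2n}E$ is bijective for all $n$, where $\sigma$ is the sign representation. So $y_i$ refines to a $Z\times\Theta$-equivariant map $S^{(2^i-1)(1+\sigma)}\to E$, and we take the corresponding cofiber.

Now apply tensor induction of $E$-modules from $Z\times\Theta$ to $C\times\Theta$, and take the tensor product over $i$. This gives a $C\times\Theta$-equivariant module $\widetilde M$ under $E$, whose underlying $\Theta$-equivariant module is
\[
 \bigotimes_{1\leq i<f,\ 0\leq j<p}E/\zeta^jy_i.
\]
Put $M=\widetilde M^{h\Theta}$. The averaging idempotent for $\Theta$ gives a $C$-equivariant projection $\widetilde M\to M$, and hence the required map $E\to M$.

\emph{Step 3: the gap.} For $p=2$ we have $e=p$, so $\widetilde M=\overline E$. Here $f\geq2$, so $2(2^f-1)\geq2f+2=d$. This proves (1), and $\pi_0M=R$.

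For odd $p$ we have $\widetilde M=\overline E\otimes\bigotimes_iE/\zeta^{p-1}y_i$. So the cofiber of $\overline E\to\widetilde M$ has a finite $\Theta$-equivariant filtration with quotients $\Sigma^s\overline E$. Each $s$ is a nonempty sum of distinct terms $2p^i-1$ with $1\leq i<f$, so
\[
 2p-1\leq s\leq\sum_{i=1}^{f-1}(p-1)p^i=p^f-p.
\]
Since $p^f\geq1+(p-1)f=t+1$, we have
\[
 2(p^f-1)-(p^f-p)=p^f+p-2\geq t+2=d.
\]
Thus the $\Theta$-fixed points of this cofiber have no homotopy in degrees $-d<j\leq1$, and those of $\overline E$ have none in degrees $-d<j<0$. Again (1) holds and $\pi_0M=R$.

\emph{Step 4: the trace.} The map $(\pi_0E)^\Theta\to R$ is onto and $C$-equivariant. So $C$ acts on $R$ by ring automorphisms, trivially on the residue field, and the subgroup $Z$ acts trivially on $R$. Suppose that $|Z|=\sum_{g\in C}gm$. Since $R$ is $p$-torsion-free, we get $1=\sum_{g\in C/Z}gm$. The right side reduces to $pm=0$ in the residue field, which is impossible. This proves (2).
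\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmx:coheight}, \textup{(2)}$\Rightarrow$\textup{(1)} for $(p,t)\neq(2,2)$]
Suppose that the map $r$ of \eqref{eq:r} exists. The center $\Z_p^\times$ acts trivially on $\pi_{-d}A$ by Proposition~\ref{prop:A}(2). It acts on the torsion-free group $\pi_{-d}E$ through a nonzero power of the tautological character. Hence $\pi_{-d}(r)=0$.

Consider the $C$-equivariant composite $A\to E\to M\to\tau_{<0}M$. Its source is $(-d)$-connective and its target is $(-d)$-truncated. Such a map is determined by its effect on $\pi_{-d}$, so it is null. Therefore $A\to M$ lifts to $\tau_{\geq0}M$, and we obtain a $C$-equivariant map $A\to\pi_0M$ extending the class of $1$. The target is a $p$-complete $\Z[C]$-module. By Proposition~\ref{prop:A}(1), the class of $1$ thus factors in $D(\Z[C])$ as
\[
 \Z\to\CC_{\oG_h}(\Z)\to\pi_0M.
\]
Let $i>d$ be even and let $\beta$ generate $H^i(C,\Z)$. By Proposition~\ref{prop:A}(3), the class $|Z|\beta$ maps to zero in $H^i(C,\pi_0M)$. But this group is the quotient of $(\pi_0M)^C$ by the traces, and $|Z|\beta$ maps to the class of $|Z|$. This contradicts Proposition~\ref{prop:gap}(2).
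\end{proof}

\subsection{The case $p=2$ and $h=3$}\label{ssec:tmf}

Here $d=4$, and the gap above is too short. We use instead the binary tetrahedral group $G_{24}\subset\oG_2$. It acts on the quaternions $\mathbb H$ by left multiplication, and on the imaginary quaternions $V$ by conjugation. The second action factors through $A_4=G_{24}/Z$. For a representation $W$, let $a_W\colon S^0\to S^W$ be its Euler class.

We use the following facts about the homotopy fixed point spectral sequence for $E^{hG_{24}}$. They are stated in the references over $\F_4$, and they persist under the faithfully flat extension to $\bar k$.
\begin{enumerate}
\item[(i)] The ring $H^0(G_{24},\pi_0E)=W(\bar k)[\![j]\!]$ consists of permanent cycles, and there is an invariant unit $\Delta\in\pi_{24}E$. If $\gamma$ generates $H^4(G_{24},\Z)$, then $\gamma\Delta$ detects a unit multiple of $\bar\kappa$ and $\eta\Delta$ is a permanent cycle. The class $\eta^2\gamma^2\Delta^4=(\eta\Delta)^2(\gamma\Delta)^2$ detects a nonzero element of $\pi_{90}E^{hG_{24}}$. See \cite{Bauer} and \cite[\S2]{BobkovaGoerss}.
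\item[(ii)] There is an equivalence $S^V\otimes E\simeq\Sigma^{-45}E$ of $G_{24}$-equivariant $E$-modules. This is the calculation $S^{1+V}\otimes E\simeq\Sigma^{-44}E$ of \cite[\S13]{BGHS}.
\end{enumerate}

\begin{lemma}\label{lem:euler}
The image of $a_V^2$ in $\pi_0(S^{2V}\otimes E)^{hG_{24}}$ is nonzero.
\end{lemma}

\begin{proof}
The formula $q\mapsto qi\bar q$ defines an $SU(2)$-equivariant map $\tilde\eta\colon S^{\mathbb H}\to S^V$ with $a_V=\tilde\eta\circ a_{\mathbb H}$. Its underlying map is the suspended Hopf map. As $G_{24}$ acts freely on the unit sphere of $\mathbb H$, the class $a_{\mathbb H}$ is represented by a generator $\gamma$ times the Thom class.

The map $\tilde\eta$ is represented in $H^1$ by the extension of $G_{24}$-modules given by the $E$-homology of its cofiber. The group acts on that cofiber through the connected group $SU(2)$, so each of its elements acts by a map homotopic to the identity. The extension is therefore the usual one for $\eta$.

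It follows that $a_V^2$ is represented by $\eta^2\gamma^2$ times the Thom class of $2V$. Under (ii), this Thom class is an invariant unit in $\pi_{96}E$, so it equals $c\Delta^4$ with $c\in W(\bar k)[\![j]\!]^\times$. Both $c$ and $c^{-1}$ are permanent cycles. By (i), the class $c\,\eta^2\gamma^2\Delta^4$ is nonzero on the $E_\infty$-page.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmx:coheight}, \textup{(2)}$\Rightarrow$\textup{(1)} for $(p,t)=(2,2)$]
By Proposition~\ref{prop:A}(2), the group $G_{24}$ acts on $A$ through $A_4$. The quotient of $\oG_3\times G_{24}$ by the diagonal copy of $Z$ is $G'\times G_{24}$, so
\[
 \CC_{\oG_3}(\F_2)^{hA_4}\simeq\CC_{G'\times G_{24}}(\F_2).
\]
Apply Lemma~\ref{lem:bound} to the Sylow subgroup $Q_8$ and use Proposition~\ref{prop:cochains}(2). It follows that this complex has no cohomology above degree $4$, and hence neither does $\CC_{\oG_3}(\Z)^{hA_4}$.

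The representation $2V$ is oriented of dimension $6$. Filtering $A$ by the Postnikov tower of $\SS$ therefore shows that $(S^{2V}\otimes A)^{hA_4}$ is $2$-connective. So $a_V^2$ vanishes there, and by inflation it vanishes in $\pi_0(S^{2V}\otimes A)^{hG_{24}}$. If the map $r$ of \eqref{eq:r} existed, then $a_V^2$ would vanish in $\pi_0(S^{2V}\otimes E)^{hG_{24}}$, contradicting Lemma~\ref{lem:euler}. This completes the proof of Theorem~\ref{thmx:coheight}.
\end{proof}

\end{document}
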